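# The sharp dispersion threshold for quasi-invariance of Gaussian measures under nonlinear Schrödinger and wave flows on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider semilinear Hamiltonian equations on a compact Riemannian manifold of dimension $d$, with dispersion of order $\alpha>0$ and a polynomial nonlinearity that gains $\beta\ge0$ derivatives. For every $s>d$, we determine whether the Gaussian measure $\mu_s$ with Cameron–Martin space $H^s$ is quasi-invariant. If $\alpha+\beta>d/2$, it is, with local $L^q$-bounds on the Radon–Nikodym derivatives. If $\alpha+\beta\le d/2$ and the equation is nonlinear, the transported measure is singular at almost every time. In particular, for the nonlinear Schrödinger and Klein–Gordon equations, quasi-invariance holds if and only if $d\le3$, whatever the geometry. The positive part adapts the combination of a Poincaré–Dulac normal form and the Boué–Dupuis formula used by Knezevitch [13].

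## 1. Introduction

Let $\mathcal M$ be a smooth compact connected Riemannian manifold without boundary, of dimension $d\geq 1$, with normalized volume measure. Set $\Lambda=(1-\Delta)^{1/2}$ and $\|f\|_{H^r}=\|\Lambda^rf\|_{L^2}$. We study
$$
i\partial_tu=\Omega u+\Lambda^{-\beta}F(u),\qquad (t,x)\in\mathbb R\times\mathcal M. \tag{1.1}
$$
Here $\Omega=\omega(\Lambda)$ is either $\Lambda^\alpha$ or $(-\Delta)^{\alpha/2}$, with $\alpha>0$, and $\beta\ge0$. The nonlinearity is the gradient $F=\nabla P=2\partial_{\bar z}P$ of a real polynomial $P$ on $\mathbb C=\mathbb R^2$. We write
$$\gamma=\alpha+\beta .$$
The choice $\beta=0$, $F(u)=\pm|u|^{p-1}u$ with $p$ odd gives the nonlinear Schrödinger equation (NLS, $\alpha=2$), the half-wave equation ($\alpha=1$) and the fractional NLS. The Klein–Gordon equation $\partial_t^2v+\Lambda^2v\pm v^p=0$ takes the form (1.1) with $\alpha=\beta=1$ in the variable $u=v+i\Lambda^{-1}\partial_tv$.

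**Local well-posedness.** For $\sigma>d/2$, the space $H^\sigma$ is an algebra, and a fixed point argument gives a local flow $\Phi_t$. Let $\mathcal O_t\subset H^\sigma$ be the set of data whose solution exists up to time $t$, and let
$$
\mathcal O_{t,R}=\{u\in\mathcal O_t:\ \|\Phi_\tau u\|_{H^\sigma}<R\text{ for all }\tau\text{ between }0\text{ and }t\}.
$$
These sets are open, and $\Phi_t:\mathcal O_t\to\mathcal O_{-t}$ is a homeomorphism.

**Transport of Gaussian measures.** Fix a real orthonormal eigenbasis, $\Lambda e_k=\lambda_ke_k$. Let $\mu_s$ be the law of
$$
Y=\sum_k\lambda_k^{-s}g_ke_k,
$$
where the real and imaginary parts of the $g_k$ are independent standard Gaussians. Throughout the paper,
$$
s>d,\qquad \tfrac d2<\sigma<s-\tfrac d2 .
$$
This is the whole range in which the above local theory applies $\mu_s$-almost surely. The question, raised by Tzvetkov [22], is whether
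$$
\nu_t=(\Phi_t)_\#(\mathbf 1_{\mathcal O_t}\mu_s)
$$
is absolutely continuous with respect to $\mu_s$.

On the circle, positive answers are known for Schrödinger equations with dispersion of order $\alpha>1$; see [6, 7, 13, 16, 18]. For wave equations they are known on $\mathbb T^2$ [17] and $\mathbb T^3$ [9, 19]. For NLS in higher dimension, Sun and Tzvetkov [20] treated the defocusing quintic equation on $\mathbb T^3$ with $s\ge10$, and Tolomeo and Visciglia [21] treated defocusing equations on $\mathbb T^2$ with $s>2$.

In the other direction, Oh, Sosoe and Tzvetkov [15] showed that quasi-invariance fails on the circle when the dispersion is removed altogether. Coe and Tolomeo [5] proved singularity for the Szegő equation at low regularity; see also [14] for the Navier–Stokes flow.

To our knowledge, these works leave open how much dispersion is needed, what happens for NLS and wave equations when $d\ge4$, and whether the arithmetic of the torus matters. The following two theorems answer these questions for $s>d$.

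**Theorem 1.1 (Quantitative quasi-invariance).** *Let $\gamma>d/2$. For every $t\in\mathbb R$, the measures $\nu_t$ and $\mathbf 1_{\mathcal O_{-t}}\mu_s$ are equivalent. Moreover, there is $m>0$ such that, for all $R>0$ and $1\le q<\infty$, the density $g_{t,R}$ of $(\Phi_t)_\#(\mathbf 1_{\mathcal O_{t,R}}\mu_s)$ satisfies*
$$
\|g_{t,R}\|_{L^q(\mu_s)}\le\exp\big(C_{R,q}(1+|t|)^m\big).
$$

**Theorem 1.2 (Singularity).** *Let $\gamma\le d/2$ and $\partial_{\bar z}^2P\not\equiv0$. Then $\nu_t\perp\mu_s$ for Lebesgue-almost every $t\in\mathbb R$.*

The condition on $P$ excludes only $c|z|^2$ plus an affine function. In that case the flow is a rotation of each mode followed by a smooth translation, so $\mu_s$ is trivially quasi-invariant.

**Corollary 1.3.** *For NLS and the Klein–Gordon equation with any odd power $p\geq3$ and either sign, on any $\mathcal M$, and for any $s>d$, one has $\nu_t\ll\mu_s$ for all $t$ if and only if $d\le3$. For the fractional NLS, this holds if and only if $\alpha>d/2$.*

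The defocusing NLS is globally well-posed in $H^\sigma$ on every compact surface, and in the cubic case on every compact three-manifold [4]. So is the defocusing cubic half-wave equation on the circle [8]. In these cases $(\Phi_t)_\#\mu_s$ is equivalent to $\mu_s$ for all $t$. For the defocusing quintic NLS on $\mathbb T^3$, which is global by [11], the condition $s\geq10$ of [20] is lowered to $s>3$.

**The method.** For Theorem 1.1 we follow the scheme of [13]. A normal form produces a modified $H^s$-energy. The Boué–Dupuis formula reduces the exponential integrability of its derivative to an estimate at $Y+V$ that is subquadratic in $\|V\|_{H^s}$, and a cutoff provides the gain. A Jensen–Hölder argument, which originates in [5, 6], then bounds the densities. Wick ordering of the correction goes back to [17], and the use of a normal form with a cancellation of paired terms to [20].

Our new step is to apply the normal form only to the part of the Hamiltonian that is quadratic in the high frequencies, and to regard the result as an operator. By Weyl's law, its Hilbert–Schmidt norm at frequency $N$ is essentially $N^{d/2-\gamma}$. The only term that could still diverge is a trace, and it vanishes identically. No counting or Strichartz estimate is used.

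For Theorem 1.2, we show that the same operator describes correlations that the flow creates among high frequencies. When $\gamma\le d/2$, they can be detected from a single sample. Detection by a high-frequency statistic is in the spirit of [5]. Conditioning on low frequencies to obtain a Gaussian linearized evolution is an idea of Bringmann [3].

**Further remarks and comments.**

- Several of the works above reach $s\le d$ for particular equations. We make no claim in that range.
- Under the hypotheses of Theorem 1.2, no invariant probability measure is absolutely continuous with respect to $\mu_s$.
- Exceptional times can occur in Theorem 1.2. Consider $i\partial_tu=\Lambda^2u+\frac12\bar u$ on $(\mathbb R/2\pi\mathbb Z)^4$. The $k$-th mode has frequency $\varpi_k=(\lambda_k^4-\frac14)^{1/2}$, and its propagator differs from a rotation by $O(\lambda_k^{-2}|\sin\varpi_kt|)$. At $t=\pi$ this is $O(\lambda_k^{-4})$, which is square summable. Thus $\nu_\pi$ is equivalent to $\mu_s$ by Kakutani's theorem.

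## 2. Preliminaries

We regard $L^2$ as a real Hilbert space, with $\langle f,g\rangle=\operatorname{Re}\int f\bar g$. Transposes, traces and Hilbert–Schmidt norms refer to this structure. We write $\Pi_J=\mathbf 1_J(\Lambda)$, $\Pi_L=\Pi_{[1,L]}$, $u_J=\Pi_Ju$, $u_k=\int ue_k$ and $f_{jk}=\int fe_je_k$. Constants may depend on the equation, on $s,\sigma,R$, and on a small parameter $\varepsilon>0$. Constants appearing in exponents, as in $N^{C\varepsilon}$ or $N^C$, are independent of $\varepsilon$ and $R$.

### 2.1. Spectral estimates and the resonant function

We use the Sobolev embeddings and the tame estimate
$$
\|fg\|_{H^a}\lesssim\|f\|_{L^\infty}\|g\|_{H^a}+\|f\|_{H^a}\|g\|_{L^\infty},\qquad a\ge0. \tag{2.1}
$$
We also use the local Weyl law [10] and the corresponding bounds on derivatives. Uniformly in $x$,
$$
L^{-d}\sum_{\lambda_k\le L}e_k(x)^2\xrightarrow[L\to\infty]{}c_{\mathcal M}>0,\qquad \sum_{\lambda_k\le L}|\nabla^ae_k(x)|^2\lesssim_a L^{d+2a}. \tag{2.2}
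$$
In particular, with $r:=\frac d2+\varepsilon<\sigma$,
$$
\sup_x\sum_k\lambda_k^{-2r}e_k(x)^2<\infty,\qquad\sum_k\lambda_k^{-2r}<\infty . \tag{2.3}
$$

For a positive function $\theta$ on $[1,\infty)$, define
$$
\Psi_\theta^\pm(\lambda,\lambda')=\frac{\theta(\lambda)\pm\theta(\lambda')}{\omega(\lambda)\pm\omega(\lambda')},\qquad\text{with }\Psi^-_\theta(\lambda,\lambda)=0 .
$$

**Lemma 2.1.** *Suppose that $\theta$ is locally Lipschitz and $|\theta'(\lambda)|\lesssim\theta(\lambda)/\lambda$. For $\lambda\ge\max(\lambda',4)$,*
$$|\Psi^\pm_\theta(\lambda,\lambda')|\lesssim\lambda^{-\alpha}\big(\theta(\lambda)+\theta(\lambda')\big).$$

*Proof.* The function $\omega$ is increasing, and $\omega'(\lambda)\simeq\lambda^{\alpha-1}$ for $\lambda\ge2$. So the denominator is $\gtrsim\lambda^\alpha$, unless the sign is $-$ and $\lambda'>\lambda/2$. In that case, apply the mean value inequality to numerator and denominator. ∎

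### 2.2. Probabilistic tools

We use two standard facts (see [1, 12]). All moments of a Hilbert-valued Gaussian polynomial of bounded degree are controlled by its second moment. The Poincaré inequality bounds $\operatorname{Var}f(Y)$ by $\mathbb E\|Df(Y)\|^2_{(H^s)'}$.

**Lemma 2.2.** *For every multiplier $\phi$ and every $q<\infty$,*
$$\big(\mathbb E\|\phi(\Lambda)Y\|_{L^\infty}^q\big)^{1/q}\lesssim_q\sup_k\lambda_k^{d/2-s+\varepsilon}|\phi(\lambda_k)|.$$

*Proof.* By (2.2), the right side controls the standard deviation of $\Lambda^{\varepsilon/2}\phi(\Lambda)Y(x)$, uniformly in $x$. Now use $W^{\varepsilon/2,q}\subset L^\infty$ for large $q$. ∎

The next lemma lets us handle coefficients that depend on $Y$ in an arbitrary way. We apply it componentwise to matrix-valued coefficients.

**Lemma 2.3.** *Let $\ell$ be a random bounded linear map from $H^r(\mathcal M;\mathbb R)$ to a Hilbert space, polynomial of degree at most three in $Y$. Then*
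$$
\big(\mathbb E\|\ell\|^q\big)^{1/q}\lesssim_q\Big(\sum_k\lambda_k^{-2r}\,\mathbb E|\ell(e_k)|^2\Big)^{1/2}\lesssim\sup_k\big(\mathbb E|\ell(e_k)|^2\big)^{1/2}.
$$
*For a bilinear map, the first inequality holds with the sum $\sum_{k,l}(\lambda_k\lambda_l)^{-2r}\,\mathbb E|\ell(e_k,e_l)|^2$.*

*Proof.* Bound the norm by the Hilbert–Schmidt norm in the basis $\lambda_k^{-r}e_k$. Then use the equivalence of moments and (2.3). ∎

**Lemma 2.4** (Boué–Dupuis [2], in the form of [6, Lemma 2.6]). *For a bounded measurable function $\mathcal F$ on $\Pi_nL^2$,*
$$
\log\mathbb E\,e^{\mathcal F(\Pi_nY)}\le\mathbb E\sup_{V\in\Pi_nL^2}\Big\{\mathcal F(\Pi_nY+V)-\tfrac12\|V\|_{H^s}^2\Big\}.
$$

## 3. Quantitative quasi-invariance for the original flow

Here we deduce Theorem 1.1 from a uniform bound for truncated flows, which is proved in Sections 4 and 5.

### 3.1. Truncation and approximation

For large dyadic $n$, let $\Phi^n_t$ be the local flow of
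$$
i\partial_tu=\Omega u+\Lambda^{-\beta}\Pi_nF(\Pi_nu), \tag{3.1}
$$
and define $\mathcal O^n_{t,R}$ in the same way as $\mathcal O_{t,R}$.

The projections $\Pi_n$ converge to the identity uniformly on compact subsets of $H^\sigma$, and $F$ is Lipschitz on bounded sets. Duhamel's formula and Grönwall's inequality therefore give
$$
u\in\mathcal O_{t,R}\ \Longrightarrow\ u\in\mathcal O^n_{t,R}\text{ for large }n,\text{ and }\Phi^n_tu\to\Phi_tu\text{ in }H^\sigma. \tag{3.2}
$$

**Proposition 3.1.** *Let $\gamma>d/2$. There is $m>0$ such that, for all $R>0$, $\eta\in(0,1)$, $t\in\mathbb R$ and Borel sets $E\subset H^\sigma$, uniformly in $n$,*
$$
\mu_s\big(u\in\mathcal O^n_{t,R}:\Phi^n_tu\in E\big)\le\exp\big(C_{R,\eta}(1+|t|)^m\big)\,\mu_s(E)^{1-\eta}. \tag{3.3}
$$

### 3.2. Proof of Theorem 1.1

If $E$ is open, (3.2) and Fatou's lemma give (3.3) with $\Phi_t$ and $\mathcal O_{t,R}$ in place of their truncations. By outer regularity this extends to Borel sets. Hence the density $g_{t,R}$ exists.

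Let $C_*$ denote the exponential factor in (3.3). Taking $E=\{g_{t,R}>y\}$ gives
$$\mu_s(g_{t,R}>y)\le(C_*/y)^{1/\eta}.$$
Choosing $\eta<1/q$ proves the $L^q$-bound.

Letting $R\to\infty$ gives $\nu_t\ll\mu_s$. Conversely, suppose $E\subset\mathcal O_{-t}$ and $\nu_t(E)=0$. Then $\Phi_{-t}E$ is $\mu_s$-null, and so $\mu_s(E)=\nu_{-t}(\Phi_{-t}E)=0$. ∎

## 4. Poincaré–Dulac normal form reduction and deterministic estimates

In this section $u\in\Pi_nL^2$, $h=\Lambda^su$ and $\theta(\lambda)=\lambda^{2s-\beta}$. Fix a dyadic $N_0$ with $N_0^{1-2\varepsilon}\ge4$ and $N_0^\varepsilon\ge2$. For dyadic $N\in[N_0,n]$, set
$$
I=(N^{1-\varepsilon},N],\quad I'=(N^{1-\varepsilon},N/2],\quad u_<=\Pi_{N^{1-2\varepsilon}}u,\quad u_>=u-u_< .
$$
For a real multiplier $\phi$, let $\partial_\phi$ denote differentiation along the vector field $u\mapsto-i\phi(\Lambda)u$. It multiplies $u_j\bar u_k$ by $-i(\phi(\lambda_j)-\phi(\lambda_k))$, and $u_ju_k$ by $-i(\phi(\lambda_j)+\phi(\lambda_k))$.

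### 4.1. The quadratic normal form

For a function $b$ with values in real symmetric $2\times2$ matrices, let
$$
\mathcal B_N(b;u)=\tfrac12\langle bu_I,u_I\rangle-\tfrac12\langle bu_{I'},u_{I'}\rangle .
$$
This is a combination of the monomials $u_j\bar u_k$, $u_ju_k$ and $\bar u_j\bar u_k$, with $(\lambda_j,\lambda_k)\in I^2\setminus I'^2$ and coefficients $O(|b_{jk}|)$. Multiply the coefficients of the first kind by $\Psi^-_\theta(\lambda_j,\lambda_k)$, and the others by $\Psi^+_\theta(\lambda_j,\lambda_k)$. The result is a real quadratic form $\langle h,K_N(b)h\rangle$, where $K_N(b)=\Pi_IK_N(b)\Pi_I$ is symmetric and linear in $b$. By construction, for fixed $b$,
$$
\partial_\omega\langle h,K_N(b)h\rangle=\partial_\theta\mathcal B_N(b;u). \tag{4.1}
$$
We also define
$$
A_N(b)=-i\,\Pi_I\Lambda^{s-\beta}\,b\,\Lambda^{-s}\Pi_{(N^{1-2\varepsilon},n]} .
$$

**Lemma 4.1.** *We have*
$$
\|K_N(b)\|_{HS}\lesssim N^{d/2-\gamma+C\varepsilon}\|b\|_{L^2},\qquad\|A_N(b)\|_{L^2\to L^2}\lesssim N^{C\varepsilon}\|b\|_{L^\infty}, \tag{4.2}
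$$
*and*
$$
\operatorname{Tr}\big(K_N(b)A_N(b)\big)=0. \tag{4.3}
$$

*Proof.* By Lemma 2.1, the entries of $K=K_N(b)$ are $O(N^{-\gamma+C\varepsilon}|b_{jk}|)$. By (2.2),
$$\sum_{\lambda_j\le N}\sum_k|b_{jk}|^2=\sum_{\lambda_j\le N}\|be_j\|_{L^2}^2\lesssim N^d\|b\|_{L^2}^2.$$
This gives the first bound. The second is immediate.

The trace in (4.3) is the Hilbert–Schmidt product of $K$ with the symmetric operator representing the form
$$
\langle h_I,A_N(b)h_I\rangle=-\partial_\theta\big(\tfrac12\langle bu_I,u_I\rangle\big).
$$
Since $K$ has no entries in $I'^2$, we may replace this form by $-\partial_\theta\mathcal B_N$. By (4.1), the latter is represented by $\mathcal JK-K\mathcal J$, where $\mathcal J=-i\Omega$. Finally, $\operatorname{Tr}(K(\mathcal JK-K\mathcal J))=0$. ∎

**Definition 4.2.** Set $W_N(b;u)=\langle h,K_N(b)h\rangle-\operatorname{Tr}K_N(b)$, and let $b_N=P''(u_<)$ be the Hessian of $P$ at $u_<$. The *energy correction* and the *modified energy* are
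$$
W^{(n)}(u)=\sum_{N_0\le N\le n}W_N(b_N;u),\qquad E^{(n)}(u)=\tfrac12\|u\|_{H^s}^2+W^{(n)}(u).
$$

### 4.2. The derivative of the modified energy

A *cubic term at scale $N$* is an expression $\int Gf_0f_1f_2$ in which:

- $f_0$ is the real or imaginary part of $\theta(\Lambda)u_{J_0}$, for an interval $J_0\subset[1,N]$;
- $f_1,f_2$ are real or imaginary parts of $u_{J_1},u_{J_2}$, for intervals $J_1,J_2\subset(N^{1-2\varepsilon},N]$;
- $G$ is a polynomial, independent of $N$, in spectral projections of $u$.

In particular $\|G\|_{H^\sigma}\lesssim1$ when $\|u\|_{H^\sigma}<R$.

**Proposition 4.3.** *Along (3.1), $\frac d{dt}E^{(n)}(u)=Q^{(n)}(u)$, where $Q^{(n)}=Q_0+\sum_{N_0\le N\le n}Q_N$ has the following structure on $\{\|u\|_{H^\sigma}<R\}$. We have $Q_0=O(1)$ and*
$$
Q_N=W_N(\dot b_N;u)+2\big\langle K_N(b_N)h,\;A_N(b_N)h+\zeta_N\big\rangle+\mathcal C_N+O(N^{-1}). \tag{4.4}
$$
*Here $\mathcal C_N$ is a sum of boundedly many cubic terms, and*
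$$
\dot b_N=P'''(u_<)\big[-i\Omega u_<-i\Lambda^{-\beta}\Pi_{N^{1-2\varepsilon}}F(u)\big],\qquad\|\zeta_N\|_{L^2}\lesssim N^s\big\||u_>|^2\big\|_{L^2}.
$$
*Moreover, $|Q_N|+|W_N(b_N;u)|\lesssim N^C$. All bounds are uniform in $n$.*

*Proof.* We first record a localization estimate. Let $f$ be a polynomial in projections of $u$ onto frequencies at most $L\le N$, possibly multiplied by $\theta(\Lambda)$ applied to one such projection. By (2.1), $\|f\|_{H^a}\lesssim_aL^{a+2s}$ for all $a\geq0$. Hence
$$
\|\Pi_{(LN^\varepsilon/2,\infty)}f\|_{L^2}\lesssim_aN^{-a}\quad\text{for every }a. \tag{4.5}
$$

Let $\mathcal P(u)=\int P(u)$. The equation gives $\frac d{dt}\frac12\|u\|_{H^s}^2=-\partial_\theta\mathcal P(u)$. Write
$$
\mathcal P(u)=\mathcal P(\Pi_{N_0/2}u)+\sum_{N_0\le N\le n}\big(\mathcal P(\Pi_Nu)-\mathcal P(\Pi_{N/2}u)\big).
$$
The first term produces $Q_0$. By Taylor expansion about $u_<$, the $N$-th summand equals
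$$
\big\langle F(u_<)+b_Nu_{(N^{1-2\varepsilon},N^{1-\varepsilon}]},\;u_{(N/2,N]}\big\rangle+\mathcal B_N(b_N;u)+\mathcal T_N .
$$
Each monomial of $\mathcal T_N$ has at least three factors with frequencies in $(N^{1-2\varepsilon},N]$.

Now apply $-\partial_\theta$. The first term contributes $O(N^{-1})$, by (4.5) with $L=N^{1-\varepsilon}$. When the derivative falls on $\mathcal T_N$, or on the coefficient $b_N$ of $\mathcal B_N$, we obtain cubic terms. There remains $-\partial_\theta\mathcal B_N(b;u)|_{b=b_N}$.

On the other hand, (4.1) gives
$$
\frac d{dt}W_N(b_N;u)=\partial_\theta\mathcal B_N(b;u)\big|_{b=b_N}+W_N(\dot b_N;u)+2\big\langle K_N(b_N)h,-i\Lambda^{s-\beta}\Pi_IF(u)\big\rangle .
$$
The first term cancels the remaining term above. In the last one, write $F(u)=F(u_<)+b_Nu_>+O(|u_>|^2)$. The contribution of $F(u_<)$ is $O(N^{-1})$, by (4.5) with $L=N^{1-2\varepsilon}$. The other two pieces give $A_N(b_N)h$ and $\zeta_N$. This proves (4.4).

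The bound $N^C$ follows from (4.2), since all projections of $u$ are bounded in $L^\infty$ and all unbounded multipliers act on frequencies at most $N$. ∎

## 5. Uniform $L^q$ integrability of the Radon–Nikodym derivatives

In this section $\gamma>d/2$. Functions on $\Pi_nL^2$ are extended to $H^\sigma$ by composition with $\Pi_n$. We write $B_R$ for the open ball of radius $R$ in $H^\sigma$.

### 5.1. The weighted Gaussian measures

Set $\rho_n=\mathbf 1_{B_R}e^{-W^{(n)}}\mu_s$. On $\Pi_nL^2$, the vector field of (3.1) is the constant antisymmetric operator $-i\Lambda^{-\beta}$ applied to a gradient, so it is divergence free. On the other modes, the flow is a rotation that preserves the Gaussian measure. A change of variables thus gives
$$
(\Phi^n_t)_\#(\mathbf 1_{\mathcal O^n_{t,R}}\rho_n)=f_t\,\rho_n,\qquad f_t=\mathbf 1_{\mathcal O^n_{-t,R}}\exp\big(E^{(n)}-E^{(n)}\circ\Phi^n_{-t}\big). \tag{5.1}
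$$

### 5.2. Two lemmas

The first lemma is the argument of [5, 6, 13], for trajectories stopped on leaving $B_R$.

**Lemma 5.1.** *For $1<q<\infty$, we have $\|f_t\|_{L^q(\rho_n)}^q\le\int e^{q|tQ^{(n)}|}\,d\rho_n$.*

*Proof.* Take $t>0$, the other case being the same. Let $\Gamma=\sup_{0<\tau\le t}\|f_\tau\|_{L^q(\rho_n)}$. This is finite, because $Q^{(n)}$ is bounded on $B_R$ for fixed $n$. For $0<\tau\le t$, we use (5.1), Jensen's inequality, the inclusion $\mathcal O^n_{\tau,R}\subset\mathcal O^n_{\tau',R}$ for $0\le\tau'\le\tau$, and Hölder's inequality:
$$
\begin{aligned}
\int f_\tau^q\,d\rho_n&=\int_{\mathcal O^n_{\tau,R}}\exp\Big((q-1)\int_0^\tau Q^{(n)}(\Phi^n_{\tau'}u)\,d\tau'\Big)d\rho_n\\
&\le\frac1\tau\int_0^\tau\!\!\int e^{(q-1)t|Q^{(n)}|}f_{\tau'}\,d\rho_n\,d\tau'\le\Gamma\Big(\int e^{qt|Q^{(n)}|}d\rho_n\Big)^{1-1/q}.
\end{aligned}
$$
Take the supremum over $\tau$ and divide by $\Gamma$. ∎

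**Lemma 5.2.** *There is $m>0$ such that, for all $R,y>0$, uniformly in $n$,*
$$
\log\int_{B_R}\exp\big(y|W^{(n)}|+y|Q^{(n)}|\big)\,d\mu_s\le C_R(1+y)^m .
$$

*Proof.* Let $u=\Pi_nY+V\in B_R$ with $V\in\Pi_nL^2$. Set
$$
\langle V\rangle=1+\|V\|_{H^s},\qquad\delta=\min\big(1,\ \sigma-\tfrac d2,\ s-d,\ \gamma-\tfrac d2\big)>0 .
$$
We write $a\preceq a'$ if $a\le N^{C\varepsilon}Xa'$, where $X\ge1$ is a random variable that does not depend on $V$ and whose moments are bounded uniformly in $N$ and $n$. We will show that
$$
|W_N(b_N;u)|+|Q_N(u)|\preceq N^{-\delta}\langle V\rangle^2. \tag{5.2}
$$

*Step 1: products of high frequencies.* We have $\|V\|_{H^\sigma}\le R+\|Y\|_{H^\sigma}\preceq1$. For $J\subset(N^{1-2\varepsilon},n]$, Lemma 2.2 and $H^r\subset L^\infty$ give
$$
\|Y_J\|_{L^\infty}\preceq N^{d/2-s},\qquad\|V_J\|_{L^\infty}\preceq N^{-\delta},\qquad\|V_J\|_{L^2}\preceq N^{-s}\langle V\rangle .
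$$
For two such intervals, it follows that
$$
\big\||u_J||u_{J'}|\big\|_{L^2}\preceq N^{-s-\delta}\langle V\rangle. \tag{5.3}
$$
In particular, $\|\zeta_N\|_{L^2}\preceq N^{-\delta}\langle V\rangle$.

*Step 2: cubic terms.* In $\int Gf_0f_1f_2$, split $f_0$ into its $Y$-part and its $V$-part. We leave $G$ unsplit.

The $V$-part of $f_0$ has $L^2$-norm at most $N^s\langle V\rangle$. By (5.3), it contributes $\preceq N^{-\delta}\langle V\rangle^2$.

The $Y$-part of $f_0$ has $L^\infty$-norm $\preceq N^{s+d/2}$. Split $f_1$ and $f_2$ as well. If one of them comes from $V$, the Cauchy–Schwarz inequality bounds the contribution by
$$N^{s+d/2}\cdot N^{-s}\langle V\rangle\cdot N^{d/2-s}\langle V\rangle=N^{d-s}\langle V\rangle^2$$
in the sense of $\preceq$.

If all three factors come from $Y$, consider $\ell(G)=\int Gf_0f_1f_2$. Each $\ell(e_k)$ is odd in $Y$, hence centered. Since $\|e_k\|_{L^2}=1$,
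$$
\|D\ell(e_k)\|_{(H^s)'}\lesssim N^s\|f_1\|_{L^\infty}\|f_2\|_{L^\infty}+N^{-s+C\varepsilon}\|f_0\|_{L^\infty}\big(\|f_1\|_{L^\infty}+\|f_2\|_{L^\infty}\big)\preceq N^{d-s}.
$$
The Poincaré inequality and Lemma 2.3 give $|\ell(G)|\preceq N^{d-s}\|G\|_{H^r}$, simultaneously for all $G$. Therefore $|\mathcal C_N|\preceq N^{-\delta}\langle V\rangle^2$.

*Step 3: the Wick-ordered forms.* Write $h=\xi+v$, where $\xi=\Lambda^s\Pi_nY$ is a standard Gaussian vector and $\|v\|_{L^2}\le\langle V\rangle$. Define
$$
\ell(b)=\big(K_N(b)\xi,\ \langle\xi,K_N(b)\xi\rangle-\operatorname{Tr}K_N(b)\big)\in L^2\times\mathbb R .
$$
For deterministic $b$ we have $\mathbb E|\ell(b)|^2=3\|K_N(b)\|_{HS}^2$. For any $b$,
$$
|W_N(b;u)|\lesssim\langle V\rangle|\ell(b)|+\langle V\rangle^2\|K_N(b)\|_{HS}. \tag{5.4}
$$

We have $\|b_N\|_{L^2}+\|\dot b_N\|_{L^2}\lesssim N^{(\alpha-\sigma)_+}$. Hence (4.2) gives
$$\|K_N(b_N)\|_{HS}+\|K_N(\dot b_N)\|_{HS}\preceq N^{-\delta}.$$

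Next, Lemma 2.3 gives $|\ell(b)|\preceq N^{d/2-\gamma}\|b\|_{H^r}$ for all $b$. Put $\kappa=(\alpha+\frac d2-s)_+$, so that $\frac d2-\gamma+\kappa\le-\delta$. By the algebra property, $\|b_N\|_{H^r}\lesssim1$ and
$$
\big\|\dot b_N-P'''(u_<)[-i\Omega Y_<]\big\|_{H^r}\lesssim1+\|\Omega V_<\|_{H^r}\preceq N^{\kappa}\langle V\rangle .
$$
For the remaining part of $\dot b_N$, apply Lemma 2.3 to the map $G\mapsto\ell(G[-i\Omega Y_<])$. The field $Y_<$ is independent of $\xi_I$, and $\|\Omega Y_<\|_{L^\infty}\preceq N^\kappa$. Conditioning on $Y_<$ and using (4.2), we see that this map has norm $\preceq N^{d/2-\gamma+\kappa}$ on $H^r$. We evaluate it at $G=P'''(u_<)$, which is bounded in $H^r$.

Thus $|\ell(b_N)|+|\ell(\dot b_N)|\preceq N^{-\delta}\langle V\rangle$. With (5.4), we conclude that
$$
|W_N(b_N;u)|+|W_N(\dot b_N;u)|\preceq N^{-\delta}\langle V\rangle^2,\qquad\|K_N(b_N)h\|_{L^2}\preceq N^{-\delta}\langle V\rangle. \tag{5.5}
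$$

*Step 4: the term containing the trace.* By (5.5), (4.2) and Step 1,
$$|\langle K_N(b_N)h,A_N(b_N)v+\zeta_N\rangle|\preceq N^{-\delta}\langle V\rangle^2.$$
It remains to estimate $\langle\xi+v,T(b_N,b_N)\xi\rangle$, where $T(b,b')=K_N(b)A_N(b')$.

In the next display, $e_k$ and $e_l$ stand for their products with fixed symmetric matrices. By (2.3), $\sum_l\lambda_l^{-2r}\|e_lf\|_{L^2}^2\lesssim\|f\|^2_{L^2}$. Applying this to each column of $T^T=A_N^TK_N$ gives
$$
\sum_{k,l}(\lambda_k\lambda_l)^{-2r}\|T(e_k,e_l)\|_{HS}^2\lesssim N^{C\varepsilon}\sum_k\lambda_k^{-2r}\|K_N(e_k)\|_{HS}^2\lesssim N^{-2\delta+C\varepsilon}.
$$
By the bilinear case of Lemma 2.3, the operator $T=T(b_N,b_N)$ satisfies
$$\|T\xi\|_{L^2}+|\langle\xi,T\xi\rangle-\operatorname{Tr}T|\preceq N^{-\delta}.$$
Since $\operatorname{Tr}T=0$ by (4.3), this completes the proof of (5.2).

*Step 5: the subquadratic bound.* Fix $\varepsilon$ so small that the loss $N^{C\varepsilon}$ in (5.2) is at most $N^{\delta/2}$. Take a weighted geometric mean of (5.2) and the bound $N^C$ of Proposition 4.3. For a small $\eta_0>0$, independent of $R$, we obtain
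$$|W_N(b_N;u)|+|Q_N|\lesssim N^{-\delta/4}X_N\langle V\rangle^{2-\eta_0},$$
where the $X_N$ have uniformly bounded moments. Summing over $N$ gives $|W^{(n)}|+|Q^{(n)}|\le X\langle V\rangle^{2-\eta_0}$, with the moments of $X\geq1$ bounded uniformly in $n$.

Finally, apply Lemma 2.4 to $\mathcal F=y\mathbf 1_{B_R}(|W^{(n)}|+|Q^{(n)}|)$, noting that $u\in B_R$ implies $\Pi_nu\in B_R$. The logarithm in the statement is at most
$$
\mathbb E\sup_V\Big\{yX\langle V\rangle^{2-\eta_0}-\tfrac12\|V\|_{H^s}^2\Big\}\lesssim\mathbb E(1+yX)^{2/\eta_0}.
$$
This proves the lemma with $m=2/\eta_0$. ∎

### 5.3. Proof of Proposition 3.1

Let $E'=\{u\in\mathcal O^n_{t,R}:\Phi^n_tu\in E\}$. By Hölder's inequality and (5.1),
$$
\mu_s(E')\le\|e^{W^{(n)}}\|_{L^q(\rho_n)}\,\rho_n(E')^{1-1/q},\qquad\rho_n(E')\le\|f_t\|_{L^q(\rho_n)}\,\rho_n(E)^{1-1/q},
$$
$$
\rho_n(E)\le\|\mathbf 1_{B_R}e^{-W^{(n)}}\|_{L^q(\mu_s)}\,\mu_s(E)^{1-1/q}.
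$$
By Lemmas 5.1 and 5.2, each of the three norms is at most $\exp(C_{R,q}(1+|t|)^m)$. Choose $q$ such that $(1-1/q)^3\ge1-\eta$. ∎

## 6. Singularity at and below the threshold

We now assume $\gamma\le d/2$. For large dyadic $N$, let $J_N=(N/2,N]$ and
$$
S_N(u)=\frac1{Z_N}\sum_{\lambda_k\in J_N}\lambda_k^{2s}u_k^2,\qquad Z_N=\sum_{\lambda_k\in J_N}\lambda_k^{-\gamma}\simeq N^{d-\gamma}\ge N^{d/2}.
$$
The sum involves $u_k^2$, not $|u_k|^2$. The functions $S_N$ are orthogonal and bounded in $L^2(\mu_s)$, so they converge weakly to zero. We will show that, after transport by the flow, suitable averages of them converge instead to
$$
\Xi(u)=-4\int\partial_{\bar z}^2P(u).
$$

### 6.1. Linearization about the low frequencies

Fix $T,R>0$, on which constants may now depend, and write $\mathcal O=\mathcal O_{T,R}$. Let $M=N^{1-\varepsilon}$ and $\Lambda_M=\max(\Lambda,M)$. Let $\mathbb E_M$ denote conditional expectation given $\Pi_MY$.

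On the event $\mathcal G_N=\{\Pi_MY\in\mathcal O\}$, set $u^\flat(t)=\Phi_t(\Pi_MY)$ and $b=P''(u^\flat)$. Let $w=w_N$ solve
$$
i\partial_tw=\Omega w+\Lambda^{-\beta}(bw),\qquad w(0)=(1-\Pi_M)Y,
$$
and let $U(t)$ be the propagator of this equation. Outside $\mathcal G_N$, set $w_N=0$. If $Y\in\mathcal O$, then $\mathcal G_N$ holds for all large $N$, and $u^\flat(t)\to\Phi_tY$ in $C([0,T];H^\sigma)$.

On $\mathcal G_N$, (2.1) and Grönwall's inequality give $\|u^\flat\|_{H^{\sigma+a}}\lesssim_aM^a$. Since $\alpha\le d/2<\sigma$, the equation then gives, for every integer $a\ge0$,
$$
\|\nabla^ab\|_{L^\infty}+\|\nabla^a\partial_tb\|_{L^2}\lesssim_aM^a. \tag{6.1}
$$
By the Leibniz rule, duality and interpolation, multiplication by $b$ is bounded for each norm $\|\Lambda_M^a\cdot\|_{L^2}$, $a\in\mathbb R$, uniformly in $N$. By the algebra property, it is also bounded on $H^r$ and $H^\sigma$. The same bounds follow for $U(t)$, $0\le t\le T$.

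In particular, given $\Pi_MY$, the vector $\Lambda^sw_{J_N}(t)$ is centered Gaussian, and its covariance has operator norm $O(1)$. Therefore
$$
\mathbb E_M\|w_{J_N}\|_{H^s}^2\lesssim N^d,\qquad\mathbb E_M\big|S_N(w)-\mathbb E_MS_N(w)\big|^2\lesssim N^dZ_N^{-2}\lesssim1. \tag{6.2}
$$

**Lemma 6.1.** *For small $\varepsilon$, we have $S_N(\Phi_tY)-S_N(w_N(t))\to0$ almost everywhere on $[0,T]\times\mathcal O$.*

*Proof.* The map $f\mapsto\big(U(t)\Lambda^{-s}(1-\Pi_M)f\big)(x)$ has norm $O(M^{r-s})$ on $L^2$. This bounds the conditional standard deviation of $w(t,x)$, so $\mathbb E\|w(t)\|_{L^4}^4\lesssim M^{4(r-s)}$.

On $\mathcal G_N\cap\{Y\in\mathcal O\}$, the functions $u=\Phi_tY$, $u^\flat$ and $w$ are bounded in $L^\infty$. The error $e=u-u^\flat-w$ vanishes at time zero, and
$$|F(u)-F(u^\flat)-bw|\lesssim|e|+|w|^2.$$
Grönwall's inequality gives $\|e(t)\|_{L^2}\lesssim\int_0^T\|w\|_{L^4}^2\,d\tau$. Also, $\|u^\flat_{J_N}\|_{H^s}$ decays faster than any power of $N$. Hence, on this event, $\|(u-w)_{J_N}\|_{H^s}$ is $O(N^{d-s+C\varepsilon})$ in mean square.

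By (6.2) and the Cauchy–Schwarz inequality,
$$
\mathbb E\big[\mathbf 1_{\mathcal G_N\cap\{Y\in\mathcal O\}}|S_N(u)-S_N(w)|\big]\lesssim Z_N^{-1}N^{d/2}N^{d-s+C\varepsilon}\lesssim N^{-(s-d)/2},
$$
uniformly in $t$. This is summable over dyadic $N$, which proves the lemma. ∎

### 6.2. The covariance of the high frequencies

We work on $\mathcal G_N$. The field $h=\Lambda_M^sw$ solves $\partial_th=(\mathcal J+A)h$, where
$$\mathcal J=-i\Omega,\qquad A=-i\Lambda^{-\beta}\Lambda_M^s\,b\,\Lambda_M^{-s}.$$
Write its conditional covariance as $\mathrm{Id}+D(t)$. The operator $D$ is bounded and satisfies, entry by entry,
$$
\dot D=[\mathcal J,D]+AD+DA^T+(A+A^T),\qquad D(0)=-\Pi_M. \tag{6.3}
$$
Write $bw=b^+w+b^-\bar w$, where $b^+$ is real and $b^-=2\partial_{\bar z}^2P(u^\flat)$. Set $m_j=\max(\lambda_j,M)$. In this section we take $\theta(\lambda)=\max(\lambda,M)^{2s}\lambda^{-\beta}$ and $\theta_j=\theta(\lambda_j)$. A direct computation gives
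$$
\big((A+A^T)h\big)_j=-i\sum_k\frac{(\theta_j-\theta_k)\,b^+_{jk}h_k+(\theta_j+\theta_k)\,b^-_{jk}\bar h_k}{(m_jm_k)^s}. \tag{6.4}
$$

To localize at frequency $N$, fix $a_0>d/\varepsilon$ and define the weight
$$\vartheta=\big((\Lambda_M/N)^{a_0}+(N/\Lambda_M)^{a_0}\big)^{-1}.$$
The operator $A^T$ is bounded for both norms $\|\Lambda_M^{\pm a_0}\cdot\|_{L^2}$, so $\vartheta^{-1}A^T\vartheta$ is bounded on $L^2$. Taking transposes, $\vartheta A\vartheta^{-1}$ is bounded on $L^2$, uniformly in $N$.

The next estimate has no loss of the form $N^\varepsilon$. This is what allows us to include the endpoint $\gamma=d/2$.

**Lemma 6.2.** *On $\mathcal G_N$, we have $\sup_{0\le t\le T}\|\vartheta D(t)\|_{HS}\lesssim N^{d/2-\gamma}$.*

*Proof.* Define $K(t)$ by
$$
(Kh)_j=-\sum_{k:\ \max(\lambda_j,\lambda_k)>M}\frac{\Psi_\theta^-(\lambda_j,\lambda_k)\,b^+_{jk}h_k+\Psi_\theta^+(\lambda_j,\lambda_k)\,b^-_{jk}\bar h_k}{(m_jm_k)^s}.
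$$
By (6.4), $[\mathcal J,K]+A+A^T=B$, where $B=\Pi_M(A+A^T)\Pi_M$. Hence
$$
\partial_t(D-K)=[\mathcal J,D-K]+AD+DA^T+B-\dot K. \tag{6.5}
$$
By the choice of $a_0$,
$$\|\vartheta B\|_{HS}+\|\vartheta D(0)\|_{HS}\lesssim(M/N)^{a_0}M^{d/2}\lesssim1.$$

We now estimate $K$ and $\dot K$. Let $L'\le L$ be dyadic with $L\gtrsim M$, and put $L''=\max(L',M)$. For $f=b$ or $f=\partial_tb$, and every integer $a\geq0$, (6.1) and (2.2) give
$$
\sum_{\lambda_j\sim L,\ \lambda_k\sim L'}|f_{jk}|^2\lesssim L^{-2a}\sum_{\lambda_k\sim L'}\|fe_k\|_{H^a}^2\lesssim_aL'^d\,(L''/L)^{2a}.
$$
On this block, Lemma 2.1 gives $|\Psi^\pm_\theta|(m_jm_k)^{-s}\lesssim L^{-\alpha}L'^{-\beta}(L/L'')^s$. At either of the two indices, the weight $\vartheta$ is $\lesssim\min(L/N,N/L)^{a_0}(L/L'')^{a_0}$.

Take $a\geq s+a_0$. Since $\frac d2-\beta\ge\alpha>0$, summation over the blocks gives
$$
\|\vartheta K\|_{HS}+\|\vartheta\dot K\|_{HS}\lesssim\sum_L\min(L/N,N/L)^{a_0}L^{-\alpha}\sum_{L'\le L}L'^{\,d/2-\beta}\lesssim N^{d/2-\gamma}.
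$$

Conjugation by $e^{t\mathcal J}$ preserves the norm $\|\vartheta\,\cdot\|_{HS}$. This norm is finite for $D$, because $\vartheta$ is Hilbert–Schmidt. Duhamel's formula for (6.5) now gives
$$
\|\vartheta D(t)\|_{HS}\lesssim N^{d/2-\gamma}+\int_0^t\|\vartheta D(\tau)\|_{HS}\,d\tau ,
$$
and we conclude by Grönwall's inequality. ∎

**Lemma 6.3.** *The functions $S_N(w_N(t))$ converge weakly to $\Xi(\Phi_tY)$ in $L^2([0,T]\times\mathcal O,\,dt\otimes\mu_s)$.*

*Proof.* By (6.2), the fluctuation $S_N(w_N)-\mathbb E_MS_N(w_N)$ is bounded in $L^2(dt\otimes\mu_s)$. For large $N$, it is orthogonal to any given square-integrable function of $t$ and finitely many $g_k$. So it converges weakly to zero.

On $\mathcal G_N$, the conditional mean is $Z_N^{-1}\sum_{\lambda_k\in J_N}p_k$, where $p_k=\mathbb E_Mh_k^2$. The number $p_k$ is a fixed linear function of the $k$-th diagonal $2\times2$ block of the covariance, and this function vanishes on the identity. From the equation for $h$,
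$$
\dot p_k=-2i\omega(\lambda_k)p_k-4i\lambda_k^{-\beta}b^-_{kk}+q_k, \tag{6.6}
$$
where $q_k$ is the same linear function of the $k$-th block of $AD+DA^T$. Since $\vartheta\simeq1$ on $J_N$, the Cauchy–Schwarz inequality and Lemma 6.2 give
$$
\sum_{\lambda_k\in J_N}\big(|p_k|+|q_k|\big)\lesssim N^{d/2}\|\vartheta D\|_{HS}\lesssim Z_N .
$$
In particular, $\mathbb E_MS_N(w_N)$ is uniformly bounded.

Divide (6.6) by $2i\omega(\lambda_k)Z_N$ and sum over $k$. We obtain
$$
\mathbb E_MS_N(w_N)=-2\int b^-(t,x)\,\frac1{Z_N}\sum_{\lambda_k\in J_N}\frac{e_k(x)^2}{\lambda_k^{\beta}\,\omega(\lambda_k)}\,dx+O(N^{-\alpha})+\partial_t\big[O(N^{-\alpha})\big].
$$
By (2.2) and summation by parts, the normalized sum tends to $1$ uniformly in $x$. So for each $Y\in\mathcal O$, the conditional mean converges to $\Xi(\Phi_tY)$ as a distribution on $(0,T)$. Its uniform bound and dominated convergence give the stated weak convergence. ∎

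### 6.3. Proof of Theorem 1.2

By Lemma 6.3, the pairs $(S_N,S_N(w_N))$ converge weakly to $(0,\Xi\circ\Phi_t)$ in $L^2(\mu_s)\oplus L^2([0,T]\times\mathcal O)$. By Mazur's lemma, finite convex combinations of these pairs, with indices tending to infinity, converge strongly. A subsequence converges almost everywhere.

Let $\widetilde S_j$ be the corresponding convex combinations of the $S_N$. Using Lemma 6.1, we get
$$
\widetilde S_j(u)\to0\quad\text{for }\mu_s\text{-a.e. }u,\qquad\widetilde S_j(\Phi_tu)\to\Xi(\Phi_tu)\quad\text{for a.e. }(t,u)\in[0,T]\times\mathcal O. \tag{6.7}
$$

Next, $\Xi\neq0$ almost surely. Indeed, fix all modes of $u$ except the constant one, $z$. Then $\Xi$ is a polynomial in $(z,\bar z)$ with the same top-degree part as $-4\partial_{\bar z}^2P$, so its zero set has Lebesgue measure zero. The set
$$
\Sigma_{T,R}=\{u:\ \widetilde S_j(u)\to0\text{ and }\Xi(u)\ne0\}
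$$
therefore has full $\mu_s$-measure. By (6.7) and Fubini's theorem, for almost every $t\in[0,T]$,
$$\mu_s\big(u\in\mathcal O_{T,R}:\Phi_tu\in\Sigma_{T,R}\big)=0.$$

Let $\Sigma$ be the intersection of the sets $\Sigma_{T,R}$ over rational $T,R>0$, so that $\mu_s(\Sigma)=1$. For $t>0$, the set $\mathcal O_t$ is the union of the corresponding $\mathcal O_{T,R}$ with $T>t$. Hence $\nu_t(\Sigma)=0$ for almost every $t>0$. The argument for $t<0$ is identical. ∎
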